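\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\def\C{\mathbb C}
\def\D{\mathbb D}
\def\R{\mathbb R}
\def\O{\mathcal O}
\def\eps{\varepsilon}
\def\ph{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\title[Boundary continuity of proper holomorphic maps]
{Boundary continuity of proper holomorphic maps between Lipschitz domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32H40, 32H35, 32B20}

\keywords{Proper holomorphic map, Hopf lemma, Lipschitz domain, subanalytic set,
quasi-hyperbolic distance}

\begin{document}

\begin{abstract}
A proper holomorphic map between bounded Lipschitz domains in $\C^n$ is shown to be
H\"older continuous up to the boundary if the boundary of the target is subanalytic
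and contains no analytic discs. A Hopf lemma of power type is proved for all bounded
Lipschitz domains. Pseudoconvexity is not assumed.
\end{abstract}

\maketitle

\section{Introduction and results}

Let $f:D\to G$ be a proper holomorphic map between bounded domains in $\C^n.$
We write $d_D$ for the distance to $\partial D,$ $B(z,r)$ for an open ball and $\D$
for the unit disc. A domain is called Lipschitz if near each boundary point it is,
in suitable orthonormal real coordinates, the region above the graph of a Lipschitz
function. A set $S\subset\C^n$ is called disc-free if every holomorphic map
$\D\to\C^n$ with values in $S$ is constant.

The classical way to extend $f$ continuously to $\overline D$ starts from the
following form of the Hopf lemma.

\begin{proposition}\label{Ra}\cite[Lemma 3.1]{Ra2} If $D$ and $G$ are smoothly bounded
and pseudoconvex, then there are $C,\alpha>0$ with
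\begin{equation}\label{pow}
d_G(f(z))\le Cd_D(z)^\alpha,\quad z\in D.
\end{equation}
\end{proposition}

Diederich and Forn\ae ss \cite{DF2} showed that $f$ is H\"older continuous if, in
addition, $\partial G$ is real-analytic. The proof of \eqref{pow} uses a bounded
plurisubharmonic exhaustion of $D,$ and so it depends on pseudoconvexity. Without this
assumption, the best results in the literature known to us are the recent ones of
Edigarian.

\begin{proposition}\label{Ed}\cite{Edi} (a) If $D$ and $G$ are $\mathcal C^1$-smooth,
then there are $C,c>0$ such that for $z$ near $\partial D,$
$$d_G(f(z))\le C\exp\left(-c\sqrt{-\log d_D(z)}\right).$$

\noindent (b) If $\partial D$ and $\partial G$ are smooth real-analytic hypersurfaces,
then $f$ extends continuously, and even holomorphically, to $\overline D.$
\end{proposition}

Two problems remain. The bound in (a) is weaker than any power of $d_D,$ and one asks
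whether \eqref{pow} itself is true without pseudoconvexity. Further, (b) allows no
corners, while the results on piecewise smooth boundaries (cf. \cite{Ber,Ra1}) concern
pseudoconvex domains. So one asks when $f$ extends continuously if $\partial G$ is only
piecewise real-analytic or, more generally, subanalytic.

Two obstacles appear in the second problem. The first is the presence of discs in
$\partial G,$ which a compact smooth real-analytic hypersurface cannot contain
\cite{DF1}. The second is the presence of cusps. Part (a) below is a variant of the
Hartogs triangle; see \cite{Fri} for an earlier example with piecewise smooth
boundaries.

\begin{example}\label{exa} There is a biholomorphism $f$ from a bounded Lipschitz
domain $D\subset\C^2$ onto a bounded semialgebraic domain $G$ such that $f$ has no
continuous extension to $\overline D.$ One may achieve either of the following:

\noindent (a) $G$ is convex, and hence Lipschitz;

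\noindent (b) $\partial G$ is disc-free.
\end{example}

Our main result says that these are the only obstacles.

\begin{theorem}\label{main} Let $f:D\to G$ be a proper holomorphic map between bounded
Lipschitz domains in $\C^n,$ and let $b$ be a cluster value of $f$ at $a\in\partial D.$
If $\partial G$ is subanalytic and disc-free near $b,$ then $f$ extends H\"older
continuously to a neighborhood of $a$ in $\overline D.$
\end{theorem}

Since $\partial D$ is compact, we get a global version.

\begin{corollary}\label{cor} Let $D$ and $G$ be bounded Lipschitz domains in $\C^n$
such that $\partial G$ is subanalytic and disc-free. Then every proper holomorphic map
$D\to G$ extends to a H\"older continuous map $\overline D\to\overline G.$
\end{corollary}

Conformal maps between plane sectors show that there is no universal H\"older
exponent. The slit disc shows that some regularity of $D$ is needed.

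Theorem \ref{main} rests on a positive answer to the first problem. To state it, let
$h_G$ be the quasi-hyperbolic distance of $G,$ that is, the length distance of the metric
$|dw|/d_G(w).$ By a proper holomorphic correspondence we mean an analytic set
$A\subset D\times G$ of pure dimension $n$ whose projections to $D$ and $G$ are proper.
The graph of $f$ is an example.

\begin{theorem}\label{hopf} Let $A$ be a proper holomorphic correspondence between
a bounded Lipschitz domain $D$ and a bounded domain $G$ in $\C^n.$

\noindent (a) For any $w_0\in G$ there is $C>0$ such that
$$-\log d_D(z)\le C(h_G(w_0,w)+1),\quad (z,w)\in A.$$

\noindent (b) If $G$ is also Lipschitz, then there are $C,\alpha>0$ such that
$$C^{-1}d_D(z)^{1/\alpha}\le d_G(w)\le Cd_D(z)^\alpha,\quad (z,w)\in A.$$
\end{theorem}

By (a), inequality \eqref{pow} holds whenever $h_G(w_0,\cdot)\le C_1-C_2\log d_G.$
This is the quasi-hyperbolic boundary condition of \cite{GM}, satisfied by all John
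domains. It may replace the Lipschitz condition on $G$ in Theorem \ref{main}, with the
same proof.

The Cauchy inequalities and \eqref{pow} give $|\det f'|\le C(d_G\circ f)^{-n/\alpha}.$
Since $d_G^{-1/2}$ is integrable on a bounded Lipschitz domain, a change of variables
yields the following.

\begin{corollary} If $f:D\to G$ is a proper holomorphic map between bounded Lipschitz
domains in $\C^n,$ then $\det f'\in L^p(D)$ for some $p>2.$
\end{corollary}

The two theorems will be derived from two propositions. The first one provides
a substitute for a plurisubharmonic exhaustion. Define $R:D\to(0,\infty)$ by
$$\frac1{R(z)}=\sup\left\{\left|\frac{\partial_X^kg(z)}{k!}\right|^{1/k}:
g\in\O(D),\ |g|\le1,\ |X|=1,\ k\ge1\right\},$$
where $\partial_X$ is the complex derivative in the direction $X.$

\begin{proposition}\label{psh} For any bounded Lipschitz domain $D$ in $\C^n$ there are
$C_0,t_0>0$ and continuous plurisubharmonic functions $u_t$ on $D,$ $0<t\le t_0,$
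such that
$$\log(1+R/t)\le-u_t\le\log(1+R/t)+C_0.$$
\end{proposition}

The second one says that a disc-free subanalytic set is disc-free in a quantitative
sense. For smooth real-analytic boundaries such an estimate is \cite[Lemma 4.1]{Edi}.
The proof there uses D'Angelo's bound for the order of contact of curves with
a hypersurface. We use Segre varieties and induction on the dimension instead.

\begin{proposition}\label{disc} For any non-empty compact subanalytic disc-free set
$S\subset\C^n$ there are $C,\beta>0$ with the following property. If $0<\eps\le1$ and
$\ph\in\O(\D,\C^n)$ satisfies $\dist(\ph,S)\le\eps$ on $\D,$ then
$$|\ph'(0)|\le C\eps^\beta.$$
\end{proposition}

These results do not settle the extension problem for arbitrary
$\mathcal C^\infty$-smooth boundaries, for which the last estimate may fail.

Propositions \ref{psh} and \ref{disc} are proved in Section 2. In Section 3 we deduce
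both theorems and construct Example \ref{exa}. In Section 4, Corollary \ref{cor} is
applied to holomorphic extension across the boundary.

\section{Proofs of Propositions \ref{psh} and \ref{disc}}

The Lipschitz condition will be used in the following form. There are $c\in(0,1),$
$t_0>0,$ finitely many open sets $U_j$ covering $\overline D,$ and unit vectors $\nu_j$
such that
\begin{equation}\label{cone}
B(z+t\nu_j,ct)\subset D,\quad z\in\overline D\cap U_j,\ 0<t\le t_0.
\end{equation}

\noindent{\it Proof of Proposition \ref{psh}.} We shall translate $-\log R$ inward and
glue the translates. For $-\log d_D$ on a pseudoconvex domain, this construction is due to
Kerzman and Rosay \cite{KR} and Demailly \cite{Dem}; see also Harrington \cite{Har}.

The Cauchy inequalities give $R\ge d_D,$ and affine functions $g$ give $R\le\diam D.$
Let $g\in\O(D),$ $|g|\le1,$ and $z\in D.$ By the definition of $R,$ the homogeneous
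expansion of $g$ at $z$ converges on $B(z,R(z))$ to a holomorphic function $\tilde g$ with
$$|\tilde g(z')|\le\left(1-|z'-z|/R(z)\right)^{-1}.$$
Applying this to $g^m$ and letting $m\to\infty,$ we see that $|\tilde g|\le1.$
Note that $\tilde g=g$ on $B(z,d_D(z)).$ So the Schwarz lemma gives
\begin{equation}\label{sch}
|g(z')-g(z)|\le2d_D(z)/R(z),\quad z'\in B(z,d_D(z)).
\end{equation}
For the same $z',$ the Cauchy inequalities for $\tilde g$ give $R(z')\ge R(z)-|z'-z|.$
Hence $R$ is locally 1-Lipschitz, and thus 1-Lipschitz on every segment in $D.$
The function $-\log R$ is continuous and it is a supremum of plurisubharmonic functions.
So it is plurisubharmonic.

Let $z\in D\cap U_j$ and $0<t\le t_0.$ By \eqref{cone},
\begin{equation}\label{shift}
\frac c3(R(z)+t)\le\max\{R(z)-t,ct\}\le R(z+t\nu_j)\le R(z)+t;
\end{equation}
for the first inequality, consider the cases $R(z)\ge2t$ and $R(z)<2t.$

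Fix $q>\log(3/c),$ open sets $V_j\Subset U_j$ which still cover $\overline D,$ and
functions $\chi_j\in\mathcal C_0^\infty(U_j)$ with $0\le\chi_j\le q$ and $\chi_j=q$ on $V_j.$
Take $K>0$ such that all $\chi_j+K|z|^2$ are plurisubharmonic, and put
$$P_t(z)=K|z|^2+\max_{j:\,z\in U_j}\left(\chi_j(z)-\log R(z+t\nu_j)\right),\quad z\in D.$$
By \eqref{shift}, a term with $z\notin\supp\chi_j$ is smaller than any term with $z\in V_i.$
So near a given point $z_0\in D$ the maximum may be taken over the fixed set of indices $j$
with $z_0\in\supp\chi_j.$ Therefore $P_t$ is continuous and plurisubharmonic. Moreover,
\eqref{shift} gives
$$0\le P_t+\log(R+t)\le C_0:=2q+K\sup_D|z|^2.$$
The functions $u_t=P_t+\log t-C_0$ are as required.\qed
\smallskip

\noindent{\it Proof of Proposition \ref{disc}.} We call a set or a function definable if it
is globally subanalytic. Compact subanalytic sets are definable, and so is any set
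described by a first-order formula in terms of definable sets. We need four facts; for the
first two, and for stratifications, see \cite{DM}.

\noindent(i) The members of a definable family of sets have a bounded number of connected
components.

\noindent(ii) If $\mu$ is a positive definable function on an interval $(0,s_0),$ then
$\mu(s)\ge s^k$ for some integer $k\ge1$ and all small $s.$

\noindent(iii) The set of points near which a definable function on $\R^m$ is real-analytic
is definable \cite{Tam}.

\noindent(iv) A definable real-analytic function on an open set $U\subset\R^m$ extends to
a definable holomorphic function on an open neighborhood of $U$ in $\C^m$ \cite{Kai}.
\smallskip

{\it Step 1. Complexification.} Let $U\subset\C^n$ be the open set where
$\dist(\cdot,S)^2$ is real-analytic, and let $S_1=S\setminus U.$ By (iii), $S_1$ is a compact
subanalytic set. Since $U$ contains every point near which $S$ is a real-analytic
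manifold, a stratification of $S$ shows that $S_1$ is empty or $\dim S_1<\dim S.$
In the latter case we assume, by induction, that the proposition holds for $S_1.$

By (iv), there are a definable open set $\Omega\subset\C^n\times\C^n$ containing $(a,a)$ for
all $a\in S\setminus S_1,$ and a definable function $\rho(z,w)$ on $\Omega,$ holomorphic in
$(z,\overline w),$ such that
$$|\rho|<1\ \mbox{ on }\Omega,\qquad\rho(z,z)=\dist(z,S)^2\ \mbox{ if }(z,z)\in\Omega.$$
Indeed, it is enough to remove from the domain of the extension the points where
$|\rho|\ge1$ and the points $(z,z)$ with $z\notin U.$

Call a ball $B\subset\C^n$ admissible if $B\times B\subset\Omega.$ Then
$\rho(w,z)=\overline{\rho(z,w)}$ on $B\times B,$ since this is true on the diagonal.
For $T\subset B$ consider the complex analytic set
$$T^*=\{z\in B:\rho(z,w)=0\mbox{ for all }w\in T\}.$$

{\it Step 2. The number of irreducible components of $T^*$ is bounded independently of
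$B$ and $T.$}

The sets $T^*$ with $B$ admissible and $\#T\le m$ form a definable family. A point of
a complex analytic set is regular if and only if the set is a real $\mathcal C^1$-submanifold
near it. (The tangent spaces of such a submanifold are complex on a dense set, and hence
everywhere.) This is a first-order condition, so the regular parts of these sets also form
a definable family. Their connected components correspond to the irreducible components.
Thus (i) gives a bound $N_m$ when $\#T\le m.$ We take $N_m$ increasing in $m.$

For arbitrary $T,$ we construct finite sets $\emptyset=T_0\subset T_1\subset\dots\subset T.$
For each irreducible component $Y$ of $T_k^*$ with $Y\not\subset T^*,$ choose $w\in T$ such
that $\rho(\cdot,w)\not\equiv0$ on $Y.$ Adding these points to $T_k,$ we get $T_{k+1}.$
A component of $T_{k+1}^*$ which is not contained in $T^*$ is a proper subset of one of
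these $Y.$ So the components of $T_k^*$ not contained in $T^*$ have dimension at most $n-k,$
and hence $T^*=T_{n+1}^*.$ Since $\#T_{k+1}\le\#T_k+N_{\#T_k},$ the number $\#T_{n+1}$ is
uniformly bounded, and the claim follows.
\smallskip

{\it Step 3. There is $N$ such that no admissible ball contains distinct points
$z_1,\dots,z_N$ with $\rho(z_i,z_j)=0$ for all $i,j.$}

The argument goes back to Diederich and Forn\ae ss \cite{DF1}; finite configurations of this
kind are used in \cite{ARS}. Let $E$ be such a set of points. Then $E\subset E^*,$ and so
$E\subset E^{**}\subset E^*.$ Any $z\in E^{**}$ belongs to $E^*,$ whence $\rho(z,z)=0$ and
$z\in S.$ As $S$ is disc-free, the analytic set $E^{**}$ is discrete. By Step 2, its
cardinality is uniformly bounded, and then so is $\#E.$
\smallskip

{\it Step 4. A quantitative form of Step 3.} The maps $\ph$ in the statement are uniformly
bounded. So there is $M\ge1,$ depending only on $S,$ such that $|\ph'|,|\ph''|\le M$ on
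$\frac12\D.$

For $s>0$ consider the compact set $K_s=\{a\in S:\dist(a,S_1)\ge s\},$ where
$\dist(\cdot,\emptyset)=+\infty.$ The supremum of the numbers $r\le1$ such that $B(a,2r)$ is
admissible for all $a\in K_s$ is a positive definable function of $s.$ By (ii), there is an
integer $k\ge1$ such that $B(a,2s^k)$ is admissible whenever $s$ is small and $a\in K_s.$

For such $s,$ let $\mu(s)$ be the infimum of $\max_{i,j}|\rho(z_i,z_j)|$ over all $a\in K_s$
and $z_1,\dots,z_N\in\overline{B(a,s^k)}$ with
\begin{equation}\label{sep}
|z_i-z_j|\ge\frac{s^{k+1}}{8MN},\quad i\ne j.
\end{equation}
If there are no such points, put $\mu(s)=1.$ The function $\mu$ is definable, and it is
positive by Step 3 and compactness. Using (ii) again, we find $l\ge1$ and $s_0\le1/2$ such
that $\mu(s)$ is defined and
\begin{equation}\label{mu}
\mu(s)\ge s^l,\quad 0<s\le s_0.
\end{equation}

{\it Step 5. The estimate.} Let $\lambda=|\ph'(0)|\in(0,M]$ and $\sigma=\lambda/(4M).$
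On $2\sigma\D$ we have $|\ph'-\ph'(0)|\le\lambda/2,$ and hence
\begin{equation}\label{inj}
|\ph(\zeta)-\ph(\eta)|\ge\lambda|\zeta-\eta|/2,\quad\zeta,\eta\in2\sigma\D.
\end{equation}

Put $s=c_1\lambda^m.$ We may choose $c_1>0$ small and $m\ge1$ large, depending only on $S,$
so that $s\le\min\{s_0,\lambda/2\}$ and
$$\dist(\ph(\zeta_0),S_1)>2s\quad\mbox{for some }\zeta_0\in\sigma\D.$$
This is clear if $S_1=\emptyset.$ Otherwise, let $C_1,\beta_1$ be the constants for $S_1.$
If there were no such $\zeta_0,$ the induction hypothesis for $\zeta\mapsto\ph(\sigma\zeta)$
would give $\lambda^2/(4M)\le C_1(2s)^{\beta_1}.$ This is false when $m\beta_1\ge2$ and $c_1$
is small.

Set $r=s^k.$ If $\eps\ge r/2,$ then $\eps$ is bounded below by a constant times a fixed power
of $\lambda,$ which is the desired inequality.

Let $\eps<r/2,$ and let $a\in S$ be a nearest point to $\ph(\zeta_0).$ Then $a\in K_s.$
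Since $\tau:=r/(2M)\le\sigma,$ the map $\psi(\zeta)=\ph(\zeta_0+\tau\zeta)$ sends $\D$ into
$B(a,r).$ The function
$$\Phi(x,y)=\rho\left(\psi(x+iy),\psi(\overline x+i\overline y)\right)$$
is holomorphic on the bidisc $|x|,|y|<1/2.$ It satisfies $|\Phi|<1$ there, and
$|\Phi|\le\eps^2$ when $x$ and $y$ are real. The two-constants theorem, applied in $x$ and
then in $y,$ gives an absolute constant $\omega>0$ such that $|\Phi|\le\eps^\omega$ for
$|x|,|y|\le1/4.$ Hence
$$|\rho(\psi(\zeta),\psi(\eta))|\le\eps^\omega,\quad|\zeta|,|\eta|\le1/4.$$
By \eqref{inj}, the mutual distances of the points $z_j=\psi(j/(4N)),$ $1\le j\le N,$ are at
least $\lambda\tau/(8N).$ Since $\lambda\ge2s,$ these points satisfy \eqref{sep}.
Now \eqref{mu} gives $(c_1\lambda^m)^l\le\eps^\omega,$ which completes the proof.\qed

\section{Proofs of Theorems \ref{hopf} and \ref{main} and of Example \ref{exa}}

\noindent{\it Proof of Theorem \ref{hopf}.} (a) Both projections of $A$ are finite branched
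coverings; in particular, they are open and surjective (cf. \cite{Chi}). We shall bound
$R(z)$ from below and from above for $(z,w)\in A.$

With $u_t$ as in Proposition \ref{psh}, put
$$r(w)=\min_{(z,w)\in A}R(z),\qquad v_t(w)=\min_{(z,w)\in A}(-u_t(z)).$$
These functions are continuous on $G.$ The function $-v_t$ is plurisubharmonic outside
a proper analytic subset, and hence on $G.$ So $v_t$ is superharmonic, and
\begin{equation}\label{vt}
0<\log(1+r/t)\le v_t\le\log(1+r/t)+C_0.
\end{equation}

Let $B_w$ be the closed ball with center $w$ and radius $d_G(w)/4,$ and let
$m(w)=\min_{B_w}r>0.$ If $w'\in B_w,$ then $B_{w'}$ lies in the closed ball with center $w$
and radius $9d_G(w)/16.$ Compare $v_t$ with a radial harmonic function on the shell
$1/4<|\cdot-w|/d_G(w)<3/4.$ The minimum principle gives $\theta=\theta(n)>0$ such that
$$\min_{B_{w'}}v_t\ge\theta\min_{B_w}v_t.$$
Fix $L\ge(\diam D)/t_0$ with $\theta\log L\ge C_0+\log2,$ and take $t=m(w)/L\le t_0.$
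By \eqref{vt}, $v_t\ge\log L$ on $B_w.$ Then $v_t\ge C_0+\log2$ on $B_{w'},$ and \eqref{vt}
shows that $r\ge t$ there. Thus
\begin{equation}\label{har}
m(w')\ge m(w)/L,\quad w'\in B_w.
\end{equation}

Join $w_0$ to $w$ by a curve of quasi-hyperbolic length less than $h_G(w_0,w)+1.$ Let
$w_{i+1}$ be the first point of this curve after $w_i$ which lies on $\partial B_{w_i},$ or
the endpoint $w$ if there is no such point. Each of the resulting arcs, except possibly the
last one, has quasi-hyperbolic length at least $1/5.$ So \eqref{har} implies that
\begin{equation}\label{low}
R(z)\ge m(w)\ge m(w_0)L^{-5h_G(w_0,w)-6},\quad(z,w)\in A.
\end{equation}

The upper bound adapts the last step in the proof of \cite[Lemma 3.1]{Edi}.
Let $w^1(\zeta),\dots,w^p(\zeta)\in G$ be the points over $\zeta\in D,$ counted with
multiplicities, and fix $(z,w)\in A.$ The part of $A$ over $\{d_G\ge d_G(w)/2\}$ is compact.
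Hence there is $z'\in B(z,d_D(z)),$ close to $\partial D,$ such that $d_G(w^j(z'))<d_G(w)/2$
for all $j.$ In particular, $|w^j(z')-w|\ge d_G(w)/2.$

By compactness of the unit sphere, there is $c_2=c_2(n,p)>0$ such that for any unit vectors
$e_1,\dots,e_p$ one has $\prod_j|\langle e_j,\xi\rangle|\ge c_2$ for some unit vector $\xi.$
So, for a suitable unit vector $\xi,$ the function
$$g(\zeta)=\prod_{j=1}^p\frac{\langle w^j(\zeta)-w,\xi\rangle}{\diam G}$$
satisfies $|g(z')|\ge c_2(d_G(w)/(2\diam G))^p.$ Being symmetric in the $w^j,$ it is
holomorphic on $D.$ Moreover, $|g|\le1$ and $g(z)=0.$ Now \eqref{sch} gives
\begin{equation}\label{up}
R(z)\,d_G(w)^p\le C_2d_D(z),\quad(z,w)\in A,
\end{equation}
with $C_2$ independent of $(z,w).$

Finally, $d_G(w)\ge d_G(w_0)e^{-h_G(w_0,w)},$ because $d_G$ is 1-Lipschitz. Together with
\eqref{low} and \eqref{up}, this proves (a).
\smallskip

(b) Apply \eqref{cone} to $G.$ As in \eqref{shift}, $d_G(w+t\nu_j)\ge c(d_G(w)+t)/3$ for
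$w\in G\cap U_j$ and $0\le t\le t_0.$ The points $w+t_0\nu_j$ lie in a compact subset of $G.$
Integrating along $[w,w+t_0\nu_j],$ we find that
$$h_G(w_0,w)\le\frac3c\log\left(1+\frac{t_0}{d_G(w)}\right)+C_3.$$
So (a) gives the second inequality in (b). The first one follows by exchanging $D$ and $G,$
after adjusting $C$ and $\alpha.$\qed
\smallskip

\noindent{\it Proof of Theorem \ref{main}.} Since $f$ is proper, $b\in\partial G.$ Choose
$\sigma\in(0,1)$ such that $S=\partial G\cap\overline{B(b,4\sigma)}$ is subanalytic and
disc-free. We claim that there are $C_4>0$ and $\gamma\in(0,1)$ with
\begin{equation}\label{der}
\|f'(z)\|\le C_4d_D(z)^{\gamma-1}\quad\mbox{if }f(z)\in B(b,2\sigma).
\end{equation}

Fix $\kappa\in(0,1)$ with $\kappa\diam G\le\sigma.$ For $z$ as in \eqref{der} and $|X|=1,$ put
$$\ph(\zeta)=f(z+\kappa d_D(z)\zeta X),\quad\zeta\in\D.$$
By the Schwarz lemma, $\ph(\D)\subset B(b,3\sigma).$ By Theorem \ref{hopf} (b),
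$d_G\circ\ph\le\eps:=C(2d_D(z))^\alpha.$ If $\eps\le\sigma,$ then the points of $\partial G$
nearest to the values of $\ph$ belong to $S.$ So Proposition \ref{disc} bounds
$\kappa d_D(z)|f'(z)X|$ by a constant times $d_D(z)^{\alpha\beta}.$ If $\eps>\sigma,$ then $z$
lies in a fixed compact subset of $D.$ This proves \eqref{der}.

Next we show that $f$ takes values in $B(b,2\sigma)$ near $a.$ Let $a\in U_j$ and
$\nu=\nu_j$ as in \eqref{cone}. Choose $t_1\in(0,t_0]$ with
$$C_4\int_0^{t_1}(ct)^{\gamma-1}dt<\sigma/2.$$
For $z\in D\cap U_j$ consider the curve $\Gamma_z(t)=f(z+t\nu),$ $0\le t\le t_1.$
By \eqref{cone} and \eqref{der}, its part in $B(b,2\sigma)$ has length less than $\sigma/2.$
So, if $\Gamma_z$ meets $B(b,\sigma),$ then the whole curve lies in $B(b,2\sigma)$ and has
length less than $\sigma/2.$

Applying this to a sequence $z_k\to a$ with $f(z_k)\to b,$ we get
$|f(a+t_1\nu)-b|\le\sigma/2.$ Since $f$ is continuous at $a+t_1\nu\in D,$ there is a ball
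$W\subset U_j$ centered at $a$ such that $\Gamma_z(t_1)\in B(b,\sigma)$ for all $z\in D\cap W.$
Then $f(z)=\Gamma_z(0)\in B(b,2\sigma),$ and so the estimate in \eqref{der} holds on $D\cap W.$

We finish with the usual Hardy--Littlewood argument. Let $z\ne z'$ be points of $D$ close to
$a,$ and let $t=2|z-z'|/c.$ By \eqref{cone}, the broken line with vertices $z,$ $z+t\nu,$
$z'+t\nu,$ $z'$ lies in $D\cap W,$ and $d_D\ge|z-z'|$ on its middle segment. Therefore
$$|f(z)-f(z')|\le2C_4\int_0^t(cs)^{\gamma-1}ds+C_4|z-z'|^\gamma=C_5|z-z'|^\gamma,$$
and the theorem follows.\qed
\smallskip

\noindent{\it Proof of Example \ref{exa}.} We use the standard fact that a bounded domain
which is star-shaped with respect to every point of some ball is Lipschitz.

(a) Let $\Sigma=\{\zeta\in\D\setminus\{0\}:|\arg\zeta|<\pi/4\}$ and
$$D=\{z\in\C\times\Sigma:|z_1|<|z_2|\},\quad G=\D\times\Sigma,\quad f(z)=(z_1/z_2,z_2).$$
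Then $f$ has no limit at $0.$ Let $z\in D,$ and let $v$ be close to $(0,1/2).$ The angle
between $z_2$ and $v_2$ is less than $\pi/3,$ and so for $0\le t\le1,$
$$|(1-t)z_2+tv_2|\ge(1-t)|z_2|+t|v_2|/2>|(1-t)z_1+tv_1|.$$
As $\Sigma$ is convex, $[z,v]\subset D.$ Hence $D$ is Lipschitz.
\smallskip

(b) For $\zeta=x+iy\in\C^2$ write $s=1/(x_1+x_2),$ and set
$$T=\{\zeta:x_1+x_2>10,\ x_j>10-s,\ |y_j|<1+s,\ j=1,2\}.$$
Note that $s<1/19$ on $\overline T.$ Let $D$ and $G$ be the images of $T$ under the injective
holomorphic maps
$$z=(e^{-\zeta_1},e^{-\zeta_2}),\qquad
w=\left(\frac{\zeta_1}{\zeta_1+\zeta_2},\frac1{\zeta_1+\zeta_2}\right),$$
and let $f(z)=w.$ Both sets are bounded and $G$ is semialgebraic. Since
$f(t,t)\to(1/2,0)$ and $f(t,t^2)\to(1/3,0)$ as $t\downarrow0,$ the map $f$ has no limit at $0.$

Consider the points $v\in D$ with $1/3<e^{10}|v_j|<1/2$ and $|\arg v_j|<1/10.$ Move from any
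point of $D$ towards such a $v$ along the flow $\dot z=v-z.$ The real parts of $z_j$ stay
positive, and $\dot\zeta_j=1-v_j/z_j.$ On $\overline T$ we have $\dot x_j\le1,$ and thus
$\dot s\ge-2s^2>-1/100.$ If $x_j=10-s,$ then $\dot x_j\ge1/2.$ If $|y_j|=1+s,$ then
$$\frac d{dt}|y_j|\le-\frac{e^{-s}}3\sin\frac9{10}<-\frac15.$$
So the trajectory cannot reach $\partial T.$ Hence $D$ is star-shaped with respect to all these
$v,$ and it is a Lipschitz domain.

The set $\partial G$ lies in the union of the image of $\partial T$ and the segment
$[0,1]\times\{0\}.$ So it suffices to see that $\partial T$ is disc-free. By real-analyticity,
a holomorphic disc in $\partial T$ satisfies one of the identities
$$(10-x_j)(x_1+x_2)=1,\qquad(\pm y_j-1)(x_1+x_2)=1.$$
If a real function $h$ and its reciprocal are both harmonic, then $h$ is constant, since
$\Delta(1/h)=2|\nabla h|^2/h^3.$ Thus $\zeta_j$ and $\zeta_1+\zeta_2$ are constant on the
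disc.\qed

\section{An application of Corollary \ref{cor}}

Diederich and Pinchuk \cite{DP} proved that a continuous CR map between smooth real-analytic
disc-free hypersurfaces in $\C^n,$ $n\ge2,$ extends holomorphically to a neighborhood of the
source. As in \cite{Edi}, this turns continuity into holomorphic extension, now for domains
with corners.

Call a boundary point regular if the boundary is a smooth real-analytic hypersurface near it.

\begin{proposition} Let $D$ and $G$ be bounded Lipschitz domains in $\C^n,$ $n\ge2,$ with
subanalytic disc-free boundaries. Then any biholomorphism $f:D\to G$ extends to a bi-H\"older
homeomorphism $\overline D\to\overline G.$ It extends biholomorphically to a neighborhood of
each regular point $a\in\partial D$ for which $f(a)$ is regular. Such points form a dense open
subset of $\partial D.$
\end{proposition}

\noindent{\it Proof.} By Corollary \ref{cor}, $f$ and $f^{-1}$ extend H\"older continuously to
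the closures. By continuity, the extensions are inverse to each other.

Let $a$ and $f(a)$ be regular. The boundary values of $f$ and $f^{-1}$ near these points are
continuous CR maps, so they extend holomorphically by \cite{DP}. By boundary uniqueness, the
extensions agree with $f$ and $f^{-1}$ inside the domains, and hence they are inverse to each
other near $a$ and $f(a).$

The non-regular points of either boundary form a closed subanalytic set of dimension at most
$2n-2.$ Such a set is nowhere dense in the boundary, which is a topological manifold of
dimension $2n-1.$ Since $f:\partial D\to\partial G$ is a homeomorphism, the last assertion
follows.\qed

\end{document}
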